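\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak g}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\tU}{\tilde U}
\newcommand{\B}{\mathbf B}
\newcommand{\cU}{\mathcal U}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cV}{\mathcal V}
\newcommand{\E}{\mathsf E}
\newcommand{\F}{\mathsf F}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}

\begin{document}

\title[Global bases and indecomposable 1-morphisms]{Global crystal bases of modified quantum algebras and indecomposable 1-morphisms}
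\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the modified quantum algebra $\tU$ of a symmetric Kac--Moody
algebra. We show that its global crystal base consists of classes of
indecomposable 1-morphisms of the Khovanov--Lauda--Rouquier 2-category in
characteristic zero. This yields Lusztig's positivity conjecture for $\tU$.
It also gives a categorification of every extremal weight module $V(\la)$
together with its global base, including the level zero modules of affine
type.
\end{abstract}

\maketitle

\section{Introduction.}

The subject of this paper is the global crystal base $\B$ of the modified
quantum algebra $\tU=\oplus_{\la\in P}\,Ua_\la$ of a symmetric Kac--Moody
algebra $\g$. The global base of the half algebra $U^+$ is made of simple
perverse sheaves, or equivalently of indecomposable projective modules over
KLR algebras \cite{L,VV,R2}. For this reason its structure constants lie in
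$\N[q,q^{-1}]$. The base $\B$ is defined instead by a limiting procedure, from
tensor products of a lowest and a highest weight module. Lusztig conjectured
\cite[25.4.2]{L} that its structure constants are positive as well.

A candidate for the objects behind $\B$ is supplied by the 2-category $\cU$ of
Khovanov--Lauda \cite{KL} and Rouquier \cite{R1}. Its Grothendieck ring is the
integral form of $\tU$, so its indecomposable 1-morphisms give a second basis.
One expects the two bases to agree in characteristic zero. Lauda \cite{La}
proved this for $\mathfrak{sl}_2$, and Webster \cite{W1} proved it in finite
type, where a lowest weight module is also a highest weight module. Outside
finite type that identification is lost. The agreement of the two bases
appears as a hypothesis in recent work of Lee \cite{Le}.

The difficulty is already present in affine type. A weight of level zero
occurs in no integrable highest weight module of positive level, and one has
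to use Kashiwara's extremal weight modules $V(\la)$ \cite{K1,K2}. Beck
\cite{Be} and Nakajima \cite{N} described the global bases of these modules by
Schur functions, and this led to the Peter--Weyl decomposition of \cite{BN}.
These results describe the level zero part of $\B$, but they do not realize it
inside $\cU$.

We prove that the two bases agree for every symmetric $\g$ and in every weight
(Theorem \ref{main}). Lusztig's conjecture follows, for both the product and
the coproduct (Theorem \ref{positivity}). We also obtain, for every
$\la\in P$, a 2-representation whose indecomposable objects give the global
base of $V(\la)$ (Theorem \ref{extremal}).

As in \cite{W1}, the main point is to exclude morphisms of nonpositive degree
between suitably shifted indecomposables, other than isomorphisms. We add a
vertex $\star$ to the Dynkin diagram, joined to each old vertex by $N$ edges.
We then send a 1-morphism $A$ to $A\E_\star v$, where $v$ is an object of
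highest weight for $\g$. For $N$ large this loses no morphism of small degree.
On the other hand, $A\E_\star v$ can be reached from an extremal object $v_w$
using raising operators only, and all morphisms between such objects come from
a KLR algebra, up to bubbles. The known result for KLR algebras then applies.

The idea of combining a larger Dynkin diagram with approximation by Demazure
modules is due to Fang and He; see \cite{FH}. They apply it to based modules
and obtain positivity theorems for $\B$, among them the case of a product in
which one factor comes from a subdiagram of finite type. Positivity for affine
$\mathfrak{sl}_n$ was treated earlier in \cite{FS,FL}. Theorem
\ref{positivity} overlaps with these works, and we claim no priority for its
statements on the coproduct and the bilinear form. What we add is the lifting
of the method to $\cU$, through Propositions \ref{full} and \ref{bound}. This
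turns every element of $\B$ into a functor, and so handles arbitrary products.

\section{The 2-category $\cU$ and background.}

This section collects the results that we quote.

Let $I$ be a finite totally ordered set, $(c_{ij})_{i,j\in I}$ a symmetric
generalized Cartan matrix, and $\g$ its Kac--Moody algebra, with Weyl group
$W$. We take the simple roots $\alpha_i$ and the simple coroots $h_i$ to be
linearly independent, and choose a weight lattice $P$ containing fundamental
weights. We write $\la_i=\langle h_i,\la\rangle$.

\subsection{Modified quantum algebras and global bases}

Let $U=U_q(\g)$, with generators $E_i,F_i,K_h$. Let $\tU_\Z$ be the
$\Z[q,q^{-1}]$-form of $\tU$, and let $x\mapsto\bar x$ be the bar involution.
We denote by $\B^\pm$ the global bases of $U^\pm$ and by $\B$ that of $\tU$.
Our $q$ is the $v^{-1}$ of \cite{L}. The coproducts used in \cite{L} and
\cite{K1} differ by exchanging the tensor factors, which affects nothing below.

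\begin{prop}[\cite{L}]\label{lusztig}\leavevmode
\begin{enumerate}
\item[(i)] \textup{(25.2, 26.3.1)} $\B$ is a bar invariant basis of $\tU_\Z$.
The symmetric bilinear form of \cite[26.1.2]{L} satisfies
$(b,b')\in\delta_{bb'}+q\Q[[q]]$ for $b,b'\in\B$.
\item[(ii)] \textup{(25.2)} The elements of $\B\cap Ua_\la$ are indexed as
$b_1\diamond_\la b_2$, with $b_1\in\B^+$ and $b_2\in\B^-$. The difference
$b_1b_2a_\la-b_1\diamond_\la b_2$ is a combination of elements
$b_1'\diamond_\la b_2'$ in which $b_1',b_2'$ have smaller heights than
$b_1,b_2$. In particular $b_1a_\la\in\B$.
\item[(iii)] \textup{(23.3, 25.2)} Let $\xi,\zeta$ be dominant and
$\la=\zeta-\xi$. The left ideal generated by the elements
$E_i^{\xi_i+1}a_\la$ and $F_i^{\zeta_i+1}a_\la$ $(i\in I)$ is spanned by a
subset of $\B$.
\item[(iv)] \textup{(14.4.13)} A monomial in the $E_i$ (resp.\ the $F_i$) is an
$\N[q,q^{-1}]$-combination of $\B^+$ (resp.\ $\B^-$). For $b\in\B^+$, the
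coproduct $\Delta(b)$ is an $\N[q,q^{-1}]$-combination of elements
$b'K_{h'}\otimes b''K_{h''}$ with $b',b''\in\B^+$.
\end{enumerate}
\end{prop}

\subsection{Mixed categories}

All our categories are additive and $\C$-linear, with graded morphism spaces
$\Hom=\oplus_d\Hom^d$. Each $\Hom^d(A,B)$ is finite dimensional and vanishes
for $d\ll0$. Objects have shifts $q^kA$, normalized by
$\dim_q\Hom(A,q^kB)=q^k\dim_q\Hom(A,B)$, and idempotents of degree zero split.
Functors preserve degrees, and $\cong$ denotes an isomorphism of degree zero.

The Krull--Schmidt theorem holds in such a category. An object $M$ is
indecomposable if and only if the algebra $\End^0(M)$ is local. The split
Grothendieck group $K_0$ is a free $\Z[q,q^{-1}]$-module on the
indecomposables taken up to shift. In particular,
\begin{equation}\label{ks}
[A]=[B]\quad\Longrightarrow\quad A\cong B .
\end{equation}
For a family of objects, its \emph{additive closure} is the full subcategory
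of summands of finite direct sums of their shifts.

The following is a variant of the notion used in \cite{W1}. It has the
advantage of being insensitive to shifts.

\begin{defn}
A category is \emph{mixed} if the following holds. Whenever $M,M'$ are
indecomposable and $f\colon M\to M'$, $g\colon M'\to M$ are nonzero homogeneous
morphisms with $\deg f+\deg g\le0$, we have $\deg f+\deg g=0$, and $f$ and $g$
are invertible.
\end{defn}

\begin{lem}\label{inherit}
A full functor takes each indecomposable to an indecomposable or to zero. If
its source is mixed, then so is the additive closure of its image.
\end{lem}

\begin{proof}
A quotient of a local algebra is local or zero, which gives the first claim.
Hence every indecomposable in the additive closure is the image of an
indecomposable. Homogeneous morphisms between such images lift to homogeneous
morphisms of the same degree, and the second claim follows.
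\end{proof}

\subsection{The 2-category}

Put $Q_{ij}(s,t)=Q_{ji}(t,s)=(s-t)^{-c_{ij}}$ for $i<j$. Let $\cU$ be the
Kac--Moody 2-category of \cite{R1} over $\C$ attached to these polynomials,
with shifts, direct sums and summands adjoined. By \cite{Br,BHLW} it is
isomorphic to the diagrammatic 2-category of \cite{KL,CL}.

Its objects are the weights. Its 1-morphisms are generated by
$\E_i\one_\la\colon\la\to\la+\alpha_i$ and
$\F_i\one_\la\colon\la\to\la-\alpha_i$, and we call a composite of these a
\emph{word}. The 2-morphisms are combinations of string diagrams made of dots,
crossings, cups and caps. Dots have degree $2$, and a crossing of two upward
strands with the same label has degree $-2$. We write $\cU\one_\la$ for the
category of 1-morphisms with source $\la$. Juxtaposition denotes horizontal
composition.

We use only the properties listed next. They are due to Khovanov and Lauda
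\cite{KL} (see \cite{BE} for general $Q_{ij}$), apart from the linear
independence in (iii), which is Webster's nondegeneracy theorem \cite{W2} and
on which (iv) depends.

\begin{prop}\label{twocat}\leavevmode
\begin{enumerate}
\item[(i)] For $i\ne j$ we have $\E_i\F_j\one_\la\cong\F_j\E_i\one_\la$. One of
$\E_i\F_i\one_\la$, $\F_i\E_i\one_\la$ is the direct sum of the other and of
shifts of $\one_\la$. There are divided powers with
$\E_i^n\one_\la\cong(\E_i^{(n)}\one_\la)^{\oplus[n]!}$, and likewise for $\F_i$.
\item[(ii)] The cups and caps make $\E_i$ and $\F_i$ biadjoint up to shift.
Those between $\one_\la$ and $\F_i\E_i\one_\la$ have degree $1+\la_i$. Those
between $\one_\la$ and $\E_i\F_i\one_\la$ have degree $1-\la_i$.
\item[(iii)] The algebra $\Pi_\la=\End(\one_\la)$ is a polynomial ring on
bubbles, with one generator of degree $2n$ for each $i\in I$ and $n\ge1$. Let
$X,Y$ be words. For each matching of their letters which respects labels and
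orientations, choose a diagram with the least number of crossings, and a point
on each strand. These diagrams, with any numbers of dots at the chosen points,
form a basis of $\Hom(X\one_\la,Y\one_\la)$ over $\Pi_\la$.
\item[(iv)] There is a ring isomorphism $K_0(\cU)\cong\tU_\Z$ taking words to
the corresponding monomials, and
\[
\dim_q\Hom(A,B)=\dim_q\Pi_\la\cdot\bigl(\,\overline{[A]},[B]\bigr)
\qquad(A,B\in\cU\one_\la).
\]
\item[(v)] Reflecting diagrams in a horizontal line and reversing their
orientations gives a contravariant equivalence $D$ of $\cU\one_\la$ with
$[DA]=\overline{[A]}$.
\end{enumerate}
\end{prop}

Suppose $n=\mu_i\ge0$. By (ii), the nested cups and caps relating
$\F_i^n\one_\mu$ and $\E_i^n\one_{\mu-n\alpha_i}$ have degree
$\sum_{k=0}^{n-1}(1-n+2k)=0$. Passing to summands and using \eqref{ks}, we get
\begin{equation}\label{biadj}
\F_i^{(n)}\one_\mu\text{ and }\E_i^{(n)}\one_{\mu-n\alpha_i}
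\text{ are biadjoint, with units and counits of degree }0.
\end{equation}

Let $\cU^+\one_\la$ be the additive closure of the words in the $\E_i$. The
next statement is our geometric input.

\begin{prop}[\cite{VV,R2}]\label{klr}
The category $\cU^+\one_\la$ is mixed.
\end{prop}

\begin{proof}
By Proposition \ref{twocat}(iii), the endomorphism algebra of the sum of the
words in the $\E_i$ of weight $\nu$ is $R(\nu)\otimes\Pi_\la$, where $R(\nu)$ is
the KLR algebra. By \cite[Theorem 3.6]{VV} or \cite{R2}, $R(\nu)$ is the graded
Ext algebra of a finite direct sum of shifted simple equivariant perverse
sheaves. It is therefore graded Morita equivalent to a nonnegatively graded
algebra whose degree zero part is a product of copies of $\C$. The same then
holds for $R(\nu)\otimes\Pi_\la$. The claim follows, since $\deg f+\deg g$ does
not change when $M$ or $M'$ is shifted.
\end{proof}

A \emph{left ideal} is a full subcategory $\cJ\subset\cU\one_\la$ which equals
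its additive closure and is stable under all $\E_i$ and $\F_i$. The quotient
$\cU\one_\la/\cJ$ is obtained by killing the morphisms which factor through
$\cJ$. It carries an action of $\cU$. Its indecomposables are those of
$\cU\one_\la$ outside $\cJ$, and these remain pairwise nonisomorphic.

\section{Extremal objects}

\subsection{An additional vertex}

Fix $N>0$. Let $I^\sharp=I\sqcup\{\star\}$, with $\star$ as largest element, and
put $c_{i\star}=c_{\star i}=-N$ for all $i\in I$. This is again a symmetric
generalized Cartan matrix. We mark everything attached to it with $\sharp$. The
letter $i$ will always denote an element of $I$, and $W$ remains the Weyl group
of $\g$.

We say that $\mu\in P^\sharp$ \emph{lies over} $\la\in P$ if $\mu_i=\la_i$ for
all $i\in I$. The defining relations with labels in $I$ involve the weights
only through these integers. So in this case there is a functor
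$\cU\one_\la\to\cU^\sharp\one_\mu$ which takes each word and diagram to itself.
We omit it from the notation.

\begin{lem}\label{base}
Let $\mu+r\alpha_\star$ lie over $\la$, put $S_r=\End(\E_\star^r\one_\mu)$, and
let $A,B\in\cU\one_\la$.
\begin{enumerate}
\item[(i)] Horizontal composition is an isomorphism
\[
\Hom(A,B)\otimes_{\Pi_\la}S_r\longrightarrow
\Hom(A\E_\star^r\one_\mu,B\E_\star^r\one_\mu).
\]
\item[(ii)] For $r=1$, the map $f\mapsto f\E_\star$ identifies the lowest nonzero
homogeneous components of $\Hom(A,B)$ and $\Hom(A\E_\star,B\E_\star)$.
\item[(iii)] For $r=1$, if $A$ is indecomposable then so is $A\E_\star$. If
$A\E_\star\cong B\E_\star$ then $A\cong B$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) We may assume that $A$ and $B$ are words. A matching for $A\E_\star^r$ and
$B\E_\star^r$ consists of a matching for $A,B$ and a permutation of the $r$
strands labelled $\star$. We can draw it as two diagrams side by side. By
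Proposition \ref{twocat}(iii), both sides are then free over $S_r$ on the dotted
diagrams for $A,B$.

(ii) The ring $S_1$ is generated by a dot and by bubbles. Thus $S_1$ and
$\Pi_\la$ are commutative and nonnegatively graded, with $\C$ in degree zero.
Write $S_1^+$ and $\Pi_\la^+$ for their augmentation ideals. By (i),
\begin{equation}\label{quot}
\Hom(A,B)/\Hom(A,B)\Pi_\la^+
=\Hom(A\E_\star,B\E_\star)/\Hom(A\E_\star,B\E_\star)S_1^+ .
\end{equation}
Neither quotient changes the lowest component.

(iii) The identification \eqref{quot} respects composition. The actions of
$\Pi_\la$ and $S_1$ commute with composition, and all morphism spaces are bounded
below. So on either side an endomorphism of degree zero which vanishes in the
quotient is nilpotent. Hence indecomposability and isomorphism can both be
tested in the common quotient.
\end{proof}

\subsection{The categories $\cC(\La)$}

Let $\La\in P^\sharp$ satisfy $\La_i\ge0$ for $i\in I$, and $\La_\star\le0$. We
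define $\cC(\La)$ to be the quotient of $\cU^\sharp\one_\La$ by the left ideal
generated by the $\E_i\one_\La$ $(i\in I)$ and $\F_\star\one_\La$. Let $v$ be the
image of $\one_\La$. Then
\begin{equation}\label{integrable}
\E_iv=\F_i^{\La_i+1}v=0,\qquad \F_\star v=\E_\star^{1-\La_\star}v=0 .
\end{equation}
Indeed, for $n=\La_i+1$ we have $E_i^nF_i^n[v]=0$ in $K_0$. So $\E_i^n\F_i^nv=0$
by \eqref{ks}, and $\End(\F_i^nv)=0$ by adjunction. The argument for $\star$ is
the same.

By \eqref{integrable}, the $U_q(\g)$-module generated by $[v]$ is a quotient of an
integrable highest weight module. Its extremal vectors $S_w[v]$, $w\in W$, are
obtained from $[v]$ by applying divided powers. Hence $S_w[v]$ is the class of an
object $v_w$, unique up to isomorphism. By \eqref{ks}, the relations among
extremal vectors hold for these objects. That is, if $n=(w\La)_i\ge0$, then
\begin{equation}\label{ext}
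v_{s_iw}\cong\F_i^{(n)}v_w,\qquad v_w\cong\E_i^{(n)}v_{s_iw},\qquad
\E_iv_w=\F_iv_{s_iw}=0 .
\end{equation}

The following proposition says that $v_w$ is as good a generator of $\cC(\La)$ as
$v$ is. It is in the spirit of the equivalences between extremal weight
categories in \cite{CR}.

\begin{prop}\label{full}
For each $w\in W$, the functor $\cU^\sharp\one_{w\La}\to\cC(\La)$,
$A\mapsto Av_w$, is full.
\end{prop}

\begin{proof}
We may assume $v\neq0$, so that all $v_w\ne0$. For $w=e$ the claim holds by
definition. Assume it for $w$, and let $s_iw>w$. Then $n=(w\La)_i\ge0$. Put
$u=v_w$, $Z=\F_i^{(n)}\one_{w\La}$ and $Z'=\E_i^{(n)}\one_{s_iw\La}$. We must
prove the claim for $Zu$. By \eqref{biadj} there are morphisms of degree zero
\[
\eta\colon\one\to Z'Z,\quad\varepsilon\colon ZZ'\to\one,\qquad
\eta'\colon\one\to ZZ',\quad\varepsilon'\colon Z'Z\to\one
\]
with $(\varepsilon Z)\circ(Z\eta)=\mathrm{id}_Z=(Z\varepsilon')\circ(\eta'Z)$.

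By assumption $\End(u)$ is a quotient of $\Pi^\sharp_{w\La}$, so $\End^0(u)=\C$.
Since $Z'Zu\cong u$ by \eqref{ext}, we get
\[
\Hom^0(Zu,ZZ'Zu)\cong\End^0(Zu)\cong\Hom^0(u,Z'Zu)\cong\C .
\]
The space on the left contains $Z\eta_u$ and $\eta'_{Zu}$. Both have left
inverses, so both are nonzero. Hence $\eta'_{Zu}=c\,Z\eta_u$ for some
$c\in\C^\times$.

Now let $\phi\colon AZu\to BZu$ be a morphism. By assumption $\phi=\psi_u$ for some
$\psi\colon AZ\to BZ$ in $\cU^\sharp$. Form the partial trace
\[
\theta=(B\varepsilon)\circ(\psi Z')\circ(A\eta')\colon A\to B .
\]
By the naturality of $\psi$,
\[
\theta_{Zu}=c\,(B\varepsilon_{Zu})\circ\psi_{Z'Zu}\circ(AZ\eta_u)
=c\,(B\varepsilon_{Zu})\circ(BZ\eta_u)\circ\psi_u=c\,\phi .
\]
Thus $\phi$ is induced by $c^{-1}\theta$.
\end{proof}

Let $\cD_w\subset\cC(\La)$ be the additive closure of the objects $Xv_w$, where $X$
is a word in the $\E_j$, $j\in I^\sharp$. This is the analogue of a Demazure
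module.

\begin{prop}\label{demazure}\leavevmode
\begin{enumerate}
\item[(i)] $\cD_w$ is mixed. Each of its indecomposables is isomorphic to $Mv_w$ for
an indecomposable $M\in\cU^{\sharp+}\one_{w\La}$.
\item[(ii)] Any finite family of objects $A\E_\star^rv$, with $A$ a 1-morphism of
$\cU$ and $r\ge0$, lies in a single $\cD_w$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Apply Lemma \ref{inherit} to the full functor of Proposition \ref{full},
restricted to $\cU^{\sharp+}\one_{w\La}$. This category is mixed by Proposition
\ref{klr} for $\g^\sharp$.

(ii) We first note that $\cD_w$ is stable under $\F_i$ if $\F_iv_w=0$. Indeed, by
Proposition \ref{twocat}(i), $\F_i\E_jXv_w$ is a summand of the direct sum of
$\E_j\F_iXv_w$ and shifts of $Xv_w$. So the claim follows by induction on the
length of the word.

Given $w$ and $i$, put $w'=s_iw$ if $(w\La)_i>0$, and $w'=w$ otherwise. By
\eqref{ext} we have $\cD_w\subset\cD_{w'}$ and $\F_iv_{w'}=0$. Start from $w=e$ and
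repeat this step along a sequence in which every $i\in I$ occurs infinitely often.
We obtain an increasing chain of categories $\cD_w$. Its union contains $v$ and is
stable under all $\E_j$ $(j\in I^\sharp)$ and all $\F_i$ $(i\in I)$. It therefore
contains every $A\E_\star^rv$.
\end{proof}

\subsection{The functor $\Psi_N$}

Fix $\la\in P$. For $N>\max_i|\la_i|$, choose $\La\in P^\sharp$ with
\begin{equation}\label{choice}
\La_i=\la_i+N\quad(i\in I),\qquad\La_\star=-N .
\end{equation}
Then $\La+\alpha_\star$ lies over $\la$, and we have a functor
\[
\Psi_N\colon\cU\one_\la\to\cC(\La),\qquad A\mapsto A\E_\star v .
\]
Both $\g^\sharp$ and $\La$ depend on $N$, while the source of $\Psi_N$ does not.

\begin{prop}\label{bound}
Let $A,B\in\cU\one_\la$. There is an integer $d$, independent of $N$, such that
every nonzero homogeneous morphism $A\E_\star\one_\La\to B\E_\star\one_\La$ which
vanishes in $\cC(\La)$ has degree at least $2N-d$.
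\end{prop}

\begin{proof}
Put $A'=A\E_\star\one_\La$ and $B'=B\E_\star\one_\La$. A morphism as in the statement
is a sum of composites $g\circ f$ of homogeneous morphisms, each passing through an
object $Z\E_i\one_\La$ or $Z\F_\star\one_\La$. It suffices to bound the degree of one
nonzero composite.

Suppose that it passes through $Z\E_i\one_\La$. Let $\eta$ and $\varepsilon'$ be the
cup and the cap between $\one_\La$ and $\F_i\E_i\one_\La$. By adjunction,
\[
f=(f'\E_i)\circ(A'\eta),\qquad g=(B'\varepsilon')\circ(g'\E_i)
\]
for homogeneous morphisms $f'\colon A'\F_i\to Z$ and $g'\colon Z\to B'\F_i$. Then
$g'\circ f'\ne0$, and by Proposition \ref{twocat}(ii)
\[
\deg(g\circ f)=2(1+\la_i+N)+\deg(g'\circ f').
\]
Since $\E_\star\F_i\cong\F_i\E_\star$, we may regard $g'\circ f'$ as a morphism
$A\F_i\E_\star\to B\F_i\E_\star$. By Lemma \ref{base}(ii), its degree is at least the
lowest degree occurring in
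$\Hom(A\F_i\one_{\la+\alpha_i},B\F_i\one_{\la+\alpha_i})$. This space is computed in
$\cU$, so it does not depend on $N$.

Suppose that the composite passes through $Z\F_\star\one_\La$. The cup and the cap
between $\one_\La$ and $\E_\star\F_\star\one_\La$ have degree $1+N$. As before, we find
$\deg(g\circ f)=2(1+N)+\deg(g'\circ f')$, where now $g'\circ f'$ is a nonzero morphism
$A\E_\star^2\to B\E_\star^2$. The algebra $S_2$ vanishes in degrees below $-2$. So by
Lemma \ref{base}(i), $\deg(g'\circ f')+2$ is at least the lowest degree occurring in
$\Hom(A,B)$.
\end{proof}

\begin{cor}\label{survive}
Let $M_1,\dots,M_k\in\cU\one_\la$ be indecomposable, and let $N$ be large. Then the
$\Psi_NM_a$ are indecomposable, and two of them are isomorphic up to shift only if the
corresponding $M_a$ are. Moreover $\Psi_N$ is injective on the lowest nonzero
component of each $\Hom(M_a,M_{a'})$.
\end{cor}

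\begin{proof}
By Proposition \ref{bound}, the identity of $M_a\E_\star$ does not vanish in
$\cC(\La)$ for $N$ large. So the first statement follows from Lemma \ref{base}(iii)
and the description of the indecomposables in a quotient by a left ideal. The second
follows from Lemma \ref{base}(ii) and Proposition \ref{bound}.
\end{proof}

\begin{prop}\label{mixed}
The category $\cU\one_\la$ is mixed for every $\la\in P$.
\end{prop}

\begin{proof}
Let $M,M'$ be indecomposable, and let $f\colon M\to M'$ and $g\colon M'\to M$ be
nonzero and homogeneous, with $\deg f+\deg g\le0$.

Assume first that $f$ and $g$ have the lowest degrees occurring in their morphism
spaces. Take $N$ large. By Corollary \ref{survive}, $\Psi_Nf$ and $\Psi_Ng$ are nonzero
morphisms between indecomposables. By Proposition \ref{demazure}, these indecomposables
lie in a mixed category $\cD_w$. Hence $\deg f+\deg g=0$, and $\Psi_Nf$ and $\Psi_Ng$
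are invertible. So $g\circ f$ and $f\circ g$ are not nilpotent. They belong to the
finite dimensional local algebras $\End^0(M)$ and $\End^0(M')$, and are therefore
invertible. Thus $f$ and $g$ are invertible.

In general, the two lowest degrees have sum at most $\deg f+\deg g\le0$. By the first
case their sum is $0$. So $f$ and $g$ are themselves of lowest degree.
\end{proof}

\begin{lem}\label{uptosign}
The class of an indecomposable $M\in\cU\one_\la$ has the form $\pm q^kb$ with $b\in\B$.
\end{lem}

\begin{proof}
Write $x=[M]=\sum_bc_b\,b$ with $c_b\in\Z[q,q^{-1}]$. Let $k$ and $l$ be the least and
the greatest exponent of $q$ occurring in the $c_b$. Let $n$ and $n'$ be the sums of the
squares of the coefficients of $q^k$ and of $q^l$ in the $c_b$. By Propositions
\ref{lusztig}(i) and \ref{twocat}(iv), (v),
\begin{align*}
\dim_q\Hom(DM,M)&=\dim_q\Pi_\la\cdot(x,x)=nq^{2k}+\text{higher terms},\\
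\dim_q\Hom(M,DM)&=\dim_q\Pi_\la\cdot(\bar x,\bar x)=n'q^{-2l}+\text{higher terms}.
\end{align*}
Here $DM$ is indecomposable, $n$ and $n'$ are positive, and $2k-2l\le0$. Proposition
\ref{mixed} gives $k=l$, and shows that every nonzero element of $\Hom^{2k}(DM,M)$ is
invertible. So $\End^0(M)$ is a division algebra of dimension $n$ over $\C$. Hence
$n=1$, and $x=\pm q^kb$.
\end{proof}

The indecomposables up to shift form a basis of $\tU_\Z$, and so does $\B$. By the lemma
they can therefore be labelled as $M_b$, $b\in\B$, with $[M_b]=\epsilon_b\,b$ and
$\epsilon_b=\pm1$. The coefficient of $b$ in the class of any word then lies in
$\epsilon_b\,\N[q,q^{-1}]$.

To find the sign, write $b=b_1\diamond_\la b_2$. Choose a monomial $x_1$ in the $E_i$ in
which $b_1$ occurs, and a monomial $x_2$ in the $F_i$ in which $b_2$ occurs. By
Proposition \ref{lusztig}(iv), the two coefficients $m_1,m_2$ are nonzero elements of
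$\N[q,q^{-1}]$. By Proposition \ref{lusztig}(ii), the coefficient of $b$ in
$x_1x_2a_\la$ is $m_1m_2$. Hence $\epsilon_b=1$, and we have proved:

\begin{thm}\label{main}
Let $\g$ be a symmetric Kac--Moody algebra. Each $b\in\B$ is the class of an
indecomposable 1-morphism $M_b$ of $\cU$, unique up to isomorphism. Every indecomposable
1-morphism is isomorphic to $q^kM_b$ for a unique pair $(k,b)\in\Z\times\B$.
\end{thm}

\section{Positivity and extremal weight modules}

\subsection{Structure constants}

Let $b=xa_\la\in\B$ with $x\in U$, and let $\la=\la'+\la''$. Write
\begin{equation}\label{coprod}
\Delta(x)(a_{\la'}\otimes a_{\la''})=\sum\hat m_b^{b',b''}\,b'\otimes b'',
\end{equation}
where $b'\in\B\cap Ua_{\la'}$ and $b''\in\B\cap Ua_{\la''}$. The sum is finite. Its
coefficients are the structure constants of the coproduct of $\tU$.

\begin{thm}\label{positivity}
Let $\g$ be a symmetric Kac--Moody algebra and let $b,b',b''\in\B$.
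\begin{enumerate}
\item[(i)] The product $bb'$ is an $\N[q,q^{-1}]$-combination of elements of $\B$.
\item[(ii)] $(b,b')\in\delta_{bb'}+q\N[[q]]$.
\item[(iii)] $\hat m_b^{b',b''}\in\N[q,q^{-1}]$.
\end{enumerate}
\end{thm}

\begin{proof}
(i) The composite $M_bM_{b'}$ is a direct sum of indecomposables, and Theorem \ref{main}
applies.

(ii) We may assume $b,b'\in Ua_\la$, as otherwise $(b,b')=0$. The space
$\Hom(M_b,M_{b'})$ is a graded summand of a free $\Pi_\la$-module and is bounded below,
so it is free. Its graded rank is $(b,b')$ by Proposition \ref{twocat}(iv). Now use
Proposition \ref{lusztig}(i).

(iii) Fix $b,\la',\la''$. For $N$ large, let $\La'$ and $\La''$ be the weights attached
to $\la'$ and $\la''$ by \eqref{choice}, and put $\La=\La'+\La''$. Then
$\La+2\alpha_\star$ lies over $\la$. Let $v',v'',v$ be the generating objects of
$\cC(\La')$, $\cC(\La'')$, $\cC(\La)$. Let $K',K'',K$ be the Grothendieck groups of these
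categories, with scalars extended to $\Q(q)$.

We claim that there is a $U^\sharp$-linear map
\[
\pi\colon K\to K'\otimes K'',\qquad[v]\mapsto[v']\otimes[v''].
\]
Let $J\subset U^\sharp a_\La$ be the left ideal generated by the elements $E_ia_\La$,
$F_i^{\La_i+1}a_\La$, $F_\star a_\La$ and $E_\star^{1-\La_\star}a_\La$. It annihilates
$[v']\otimes[v'']$, by \eqref{integrable} for $v'$ and $v''$. It is spanned by a subset
of $\B^\sharp$, by Proposition \ref{lusztig}(iii). It contains the classes of all
$Z\E_i\one_\La$ and $Z\F_\star\one_\La$, so by Theorem \ref{main} for $\g^\sharp$ it
contains the classes of all their summands. Thus $J$ contains the kernel of
$U^\sharp a_\La\to K$, which proves the claim. Since $\La'$ and $\La''$ are both dominant
for $\g$, we have $\pi[v_w]=[v'_w]\otimes[v''_w]$ for all $w\in W$.

By Proposition \ref{demazure}, the object $M_b\E_\star^{(2)}v$ lies in some $\cD_w$, and is
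a direct sum of objects $Mv_w$ with $M\in\cU^{\sharp+}\one_{w\La}$ indecomposable. Each such
$M$ is a summand of a shifted word in the $\E_j$. By Theorem \ref{main} and Proposition
\ref{lusztig}(ii), its class lies in $q^\Z\,\B^{\sharp+}a_{w\La}$. So
$bE_\star^{(2)}[v]=y[v_w]$, where $y$ is an $\N[q,q^{-1}]$-combination of $\B^{\sharp+}$.
Applying $\pi$ gives
\begin{equation}\label{compare}
\Delta(x)\,\Delta(E_\star^{(2)})\,([v']\otimes[v''])=\Delta(y)\,([v'_w]\otimes[v''_w]).
\end{equation}
By Proposition \ref{lusztig}(iv), the right side is an $\N[q,q^{-1}]$-combination of vectors
$y'[v'_w]\otimes y''[v''_w]$ with $y',y''\in\B^{\sharp+}$. By Theorem \ref{main}, each factor
here is the class of an object. So \eqref{compare} has coefficients in $\N[q,q^{-1}]$ in the
basis of $K'\otimes K''$ given by pairs of indecomposables.

Now keep only the terms in which the first factor has weight in
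$\La'+\alpha_\star+\sum_{i\in I}\Z\alpha_i$. Of the three terms of $\Delta(E_\star^{(2)})$,
only the middle one contributes. Up to a power of $q$, the left side of \eqref{compare}
becomes
\[
\Delta(x)\bigl(E_\star[v']\otimes E_\star[v'']\bigr)
=\sum\hat m_b^{b',b''}\,[\Psi_NM_{b'}]\otimes[\Psi_NM_{b''}].
\]
The sum \eqref{coprod} is finite and does not depend on $N$. So for $N$ large, Corollary
\ref{survive} shows that the $\Psi_NM_{b'}$ occurring here are indecomposable and pairwise
nonisomorphic up to shift. The same holds for the $\Psi_NM_{b''}$. Comparing coefficients
proves (iii).
\end{proof}

\subsection{The modules $V(\la)$}

Let $\la\in P$ be arbitrary, and let $u_\la$ be the extremal generator of $V(\la)$. By
\cite[\S8.2]{K1}, the kernel $I_\la$ of the map $Ua_\la\to V(\la)$, $x\mapsto xu_\la$, is
spanned by a subset of $\B$. The remaining elements of $\B\cap Ua_\la$ map bijectively onto the
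global base of $V(\la)$. Let $\cJ_\la$ be the additive closure of the $M_b$ with $b\in I_\la$.

\begin{thm}\label{extremal}
The category $\cJ_\la$ is a left ideal. The quotient $\cV(\la)=\cU\one_\la/\cJ_\la$ is a mixed
2-representation of $\cU$, and there is an isomorphism
\[
\Q(q)\otimes_{\Z[q,q^{-1}]}K_0(\cV(\la))\cong V(\la)
\]
which takes the nonzero images of the $M_b$ bijectively onto the global base. In particular,
every element of $\B$ acts on the global base of $V(\la)$ with coefficients in $\N[q,q^{-1}]$.
\end{thm}

\begin{proof}
Let $b\in I_\la$ and let $A$ be a 1-morphism. Then $[AM_b]\in I_\la$. By Theorem \ref{main}, every
$b'$ for which a shift of $M_{b'}$ is a summand of $AM_b$ has a nonzero coefficient in $[AM_b]$.
Since $I_\la$ is spanned by a subset of $\B$, such a $b'$ lies in $I_\la$. So $\cJ_\la$ is a left
ideal. The description of the Grothendieck group follows from Theorem \ref{main}. The quotient is
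mixed by Proposition \ref{mixed} and Lemma \ref{inherit}. The last statement holds because each
element of $\B$ acts by a functor.
\end{proof}

Now let $\g$ be symmetric untwisted affine, and let $\la=\sum m_i\varpi_i$ be a dominant weight of
level zero. Beck \cite{Be} and Nakajima \cite{N} show that the map
\[
\Phi_\la\colon V(\la)\to\bigotimes_iV(\varpi_i)^{\otimes m_i},\qquad
u_\la\mapsto\bigotimes_iu_{\varpi_i}^{\otimes m_i},
\]
is injective and preserves crystal lattices. In the notation of \cite[Theorem 1]{Be}, it carries the
global base onto the set of elements $s_{\mathbf c_0}(z^{-1})G(b)$, $b\in B_0(W')$, where
$s_{\mathbf c_0}$ is a product of Schur functions.

\begin{cor}
The elements $s_{\mathbf c_0}(z^{-1})G(b)$ are the images under $\Phi_\la$ of classes of
indecomposable objects of $\cV(\la)$, and up to shift every indecomposable arises in this way. Each
of these elements is an $\N[q]$-combination of tensor products of global base elements of the
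$V(\varpi_i)$.
\end{cor}

\begin{proof}
The first statement is Theorem \ref{extremal}. For the second, apply the iterated coproduct of an
element of $\B$ to $\Phi_\la(u_\la)$. By Theorem \ref{positivity}(iii) the coefficients lie in
$\N[q,q^{-1}]$. They are regular at $q=0$, because $\Phi_\la$ preserves crystal lattices.
\end{proof}

\begin{rem}
Parts (i) and (iii) of Theorem \ref{positivity} together are the conjecture \cite[25.4.2]{L}. The
proof of Theorem \ref{extremal} applies to any left or two-sided ideal of $\tU$ spanned by a subset
of $\B$. It thus lifts to $\cU$ both the tensor products of a lowest and a highest weight module
and the filtration by two-sided cells which underlies the Peter--Weyl decomposition of \cite{BN}.
Characteristic zero enters through Proposition \ref{klr}, and it cannot be dispensed with: in
characteristic $2$ the analogue of Theorem \ref{main} already fails for $U^+$ in type $A_5$
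\cite{Wi}.
\end{rem}

\end{document}
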